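\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainthm}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\homeo}{Homeo}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\inte}{int}
\newcommand{\fin}{\mathrm{Fin}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{Polish groups without tame functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nontrivial monothetic Polish group on which every tame function is constant (Theorem~\ref{main}). All of its isometric representations on Banach spaces not containing $\ell_1$ are trivial. This gives a negative answer to the question of Glasner and Megrelishvili of whether every Polish group is Rosenthal representable. It also answers Megrelishvili's question on the existence of an abelian group without nontrivial reflexive representations. We obtain the same conclusions for the homeomorphism group of the Hilbert cube, the isometry group of the Urysohn sphere, and the identity component of the homeomorphism group of any closed connected manifold of dimension at least two. The method is to stabilize an orbit by means of Hindman's theorem, as Acosta and Fern\'andez-Bret\'on (\cite{AF}) did for maps on finite trees.
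\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the class of tame actions of a topological group. These actions, which go back to K\"ohler (\cite{Ko}), include all equicontinuous actions and all actions on dendrites (\cite{GM19}). We ask whether a nontrivial Polish group must have a nontrivial one. Throughout, groups and compact spaces are Hausdorff, Banach spaces are real, and $\N=\{1,2,\ldots\}$.

\begin{definition}
Let $G$ be a topological group.
\begin{enumerate}
\item A {\bf $G$-flow} is a compact space $X$ with a jointly continuous action of $G$. It is {\bf trivial} if $gx=x$ for all $g\in G$ and $x\in X$.
\item The {\bf Ellis semigroup} $E(X,G)$ is the closure in $X^X$ of the set of maps $x\mapsto gx$, $g\in G$.
\item For a sequence $(g_n)_{n\in\N}$ in $G$ and an ultrafilter $u\in\beta\N$, the {\bf ultrafilter-limit} $g^u\in E(X,G)$ is given by $g^u(x)=u\text{-}\lim_n g_nx$.
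\end{enumerate}
\end{definition}

We use the combinatorial description of tameness (see \cite{KL,GM12}).

\begin{definition}\label{def:tame}\hfill
\begin{enumerate}
\item A sequence $(f_n)_{n\in\N}$ of real functions on a set $X$ is {\bf independent} if there are $a<b$ such that, for any disjoint finite $P,P'\subseteq\N$, some $x\in X$ satisfies $f_n(x)<a$ for all $n\in P$ and $f_n(x)>b$ for all $n\in P'$.
\item If $X$ is a $G$-flow, a function $f\in C(X)$ is {\bf tame} if no sequence $(f\circ g_n)_{n\in\N}$ with $g_n\in G$ is independent. The flow is {\bf tame} if every $f\in C(X)$ is.
\item The group $G$ is {\bf tame-trivial} if every tame function on every $G$-flow is $G$-invariant.
\end{enumerate}
\end{definition}

The tame functions {\em on the group} $G$ are those of the form $g\mapsto f(gx)$ with $f$ as in (2). Thus (3) says that all of them are constant. Much of the interest of this notion comes from representation theory.

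\begin{definition}\hfill
\begin{enumerate}
\item A {\bf representation} of $G$ on a Banach space $V$ is a continuous homomorphism from $G$ to the group $\iso(V)$ of linear isometries of $V$, with the strong operator topology.
\item A Banach space is {\bf Rosenthal} if it contains no isomorphic copy of $\ell_1$.
\item $G$ is {\bf Rosenthal representable} if some representation of $G$ on a Rosenthal space is a topological embedding.
\end{enumerate}
\end{definition}

Every topological group embeds in $\iso(V)$ for some $V$ (Teleman, \cite{Te}), and one would like to know how well behaved $V$ can be. The customary scale consists of the Hilbert, reflexive, Asplund and Rosenthal spaces, each class being contained in the next. In 1975, Herer and Christensen (\cite{HC}) used pathological submeasures to produce abelian Polish groups with no nontrivial representation on a Hilbert space. Further examples are due to Banaszczyk (\cite{Ba}) and to Schneider and Solecki (\cite{SS}). For the other three classes, the basic example is the group $\homeo_+[0,1]$ of increasing homeomorphisms of the interval.

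\begin{theorem}[Megrelishvili \cite{Me01}; Glasner and Megrelishvili \cite{GM08,GM13}]\label{known}
Every representation of $\homeo_+[0,1]$ on a reflexive space, or even on an Asplund space, is trivial. However, this group is Rosenthal representable.
\end{theorem}

Glasner and Megrelishvili proved that the tame functions on $G$ are exactly the matrix coefficients of its representations on Rosenthal spaces (\cite{GM12}). They raised the following problem, with the homeomorphism group of the Hilbert cube as a test case (see \cite{GM13,GM14,GMev}).

\begin{problem}\label{probA}
Is every Polish group Rosenthal representable? Or is there even a nontrivial Polish group that is tame-trivial?
\end{problem}

The closest result that we know of is due to Ibarluc\'ia (\cite{Ib}): on the isometry group of the Urysohn sphere, every tame function that is both left and right uniformly continuous is constant. This leaves Problem~\ref{probA} open, since a tame function need only be uniformly continuous on one side.

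The group in Theorem~\ref{known} is far from commutative, and for abelian groups already the reflexive case is in question (see Megrelishvili's problem list \cite{Me07}, and also \cite{FG}).

\begin{problem}\label{probB}
Is there a nontrivial abelian topological group all of whose representations on reflexive spaces are trivial?
\end{problem}

In this direction, Ferri and Galindo (\cite{FG}) showed that the additive group $c_0$ does not embed in $\iso(V)$ for any reflexive $V$. Of course, $c_0$ has many continuous characters, and hence many nontrivial representations. We know of no earlier solution to either problem, and we solve both with a single group.

\begin{definition}\label{def:L0}
Let $\Omega$ be a Cantor space and let $H$ be a topological group.
\begin{enumerate}
\item A {\bf submeasure} on $\Omega$ is a monotone, subadditive function $\mu$ from the clopen subsets of $\Omega$ to $[0,1]$ with $\mu(\varnothing)=0$. We also require that $\mu(E)>0$ for $E\ne\varnothing$.
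\item $S(\mu,H)$ is the group of locally constant functions $\Omega\to H$ under pointwise multiplication. It is topologized by taking as basic neighbourhoods of the identity the sets
$$\{g : \mu(\{\omega : g(\omega)\notin U\})<\varepsilon\},$$
where $\varepsilon>0$ and $U$ is a neighbourhood of the identity of $H$.
\item $L^0(\mu,H)$ is the completion of $S(\mu,H)$ in its two-sided uniformity.
\end{enumerate}
\end{definition}

Recall that a group is {\em monothetic} if it has a dense cyclic subgroup. A {\em semitopological compactification} of $G$ is a compact semigroup with separately continuous multiplication, together with a continuous homomorphism from $G$ onto a dense subset of it. We write $\T$ for the circle group.

\begin{mainthm}\label{main}
There is a submeasure $\mu$ such that, for every Polish group $H$, the group $G=L^0(\mu,H)$ is Polish, contains $H$ as a closed subgroup, and has the following properties:
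\begin{enumerate}
\item[\emph{(a)}] $G$ is tame-trivial;
\item[\emph{(b)}] for every nontrivial $G$-flow $X$ there is a sequence $(g_n)_{n\in\N}$ in $G$ such that $u\mapsto g^u$ embeds $\beta\N$ in $E(X,G)$, and $g^u$ fails to be Borel for every nonprincipal $u$;
\item[\emph{(c)}] in any representation of $G$, the orbit of each non-fixed vector contains a sequence equivalent to the unit vector basis of $\ell_1$; in particular, all representations of $G$ on Rosenthal spaces are trivial;
\item[\emph{(d)}] every semitopological compactification of $G$ is a singleton.
\end{enumerate}
Furthermore, $L^0(\mu,\T)$ is monothetic.
\end{mainthm}

\begin{remark}\label{aftermain}\hfill
\begin{enumerate}
\item The group $L^0(\mu,\T)$ settles Problems~\ref{probA} and~\ref{probB}. Other choices of $H$ give examples with other features, since $L^0(\mu,H)$ satisfies every group law that $H$ does. For instance, there is an example of exponent $2$.
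\item Properties (a)--(d) also hold for the homeomorphism group of the Hilbert cube and for the isometry group of the Urysohn sphere (see \S4.1).
\item They hold as well for the identity component $\homeo_0(M)$ of the homeomorphism group of any closed connected manifold $M$ of dimension at least $2$ (see \S4.2). So the second half of Theorem~\ref{known} is a one-dimensional phenomenon.
\end{enumerate}
\end{remark}

Our strategy comes from the work of Acosta and Fern\'andez-Bret\'on (\cite{AF}) on maps of finite trees. By repeated use of Hindman's theorem, they pass to a set of finite sums on which the relative position of two points of an orbit depends only on how the two sums are built. From this they extract an expanding arc, which makes every nonprincipal ultrafilter-limit of the iterates discontinuous. We stabilize an orbit in the same way, with the values of a function in place of the order of an arc. If two neighbouring patterns of finite unions receive different values, we extract an independent sequence. That the absence of independence forces homogeneous patterns to collapse is a principle familiar in model theory (see Scow, \cite{Sc}). The comparison of two patterns of long tuples also has precedents in the work of Raynaud (\cite{Ra}) and Kalton (\cite{Ka}) on uniform embeddings of $c_0$.

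In Section~2 we show that (a) implies (b), (c) and (d), and then prove the Ramsey-theoretic property of tame functions on which everything rests. In Section~3 we build a submeasure adapted to this property and prove the Main Theorem. Section~4 contains the examples announced in Remark~\ref{aftermain}, followed by some questions.

\section{Tameness and finite unions}

We will need Rosenthal's dichotomy in two forms.

\begin{theorem}[\cite{Ro}; see also {\cite[Theorem 14-1-7]{Ta}}]\label{rosenthal}\hfill
\begin{enumerate}
\item[\emph{(1)}] A bounded sequence in a Banach space has a subsequence that is either weakly Cauchy or equivalent to the unit vector basis of $\ell_1$.
\item[\emph{(2)}] For compact $X$, a bounded sequence in $C(X)$ has a subsequence that is either pointwise convergent or independent.
\end{enumerate}
\end{theorem}

\subsection{Basic lemmas and the first implications}

The arguments in this subsection are standard (compare \cite{BFT,GM12}), and are included for completeness.

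\begin{lemma}\label{wild}
Let $X$ be a $G$-flow, let $f\in C(X)$, and suppose that $(f\circ g_n)_{n\in\N}$ is independent. Then:
\begin{enumerate}
\item[\emph{(1)}] no subsequence of $(f\circ g_n)_{n\in\N}$ converges pointwise;
\item[\emph{(2)}] $u\mapsto g^u$ is a topological embedding of $\beta\N$ in $E(X,G)$;
\item[\emph{(3)}] if $u$ is nonprincipal, then $g^u$ is not Borel.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a<b$ witness independence. Consider the closed set
$$Y=\{x\in X : f(g_nx)\notin(a,b)\text{ for all }n\}$$
and the continuous map $p\colon Y\to\mathcal P(\N)=\{0,1\}^\N$ given by $p(x)=\{n : f(g_nx)\geq b\}$. By independence and compactness, $p$ is onto. This gives (1).

For $x\in Y$ we have $f(g^u(x))\geq b$ if $p(x)\in u$, and $f(g^u(x))\leq a$ otherwise. So the continuous map $u\mapsto g^u$ is injective, which gives (2).

If $g^u$ is Borel, the same observation shows that $p^{-1}[u]$ is Borel. Let $\lambda$ be the fair coin measure on $\{0,1\}^\N$. Since $p$ is onto, the Hahn--Banach and Riesz theorems provide a Radon probability measure $\nu$ on $Y$ whose image under $p$ is $\lambda$. Choose $\sigma$-compact sets $A\subseteq p^{-1}[u]$ and $A'\subseteq Y\setminus p^{-1}[u]$ with $\nu(A\cup A')=1$. Then $p[A]\subseteq u$ and $p[A']\subseteq\mathcal P(\N)\setminus u$ are $\sigma$-compact, and their union has full measure. Hence $u$ is $\lambda$-measurable. By Sierpi\'nski's classical theorem, this forces $u$ to be principal.
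\end{proof}

\begin{definition}
For a topological group $G$, let $T(G)$ be the set of all $g\in G$ such that $f\circ g=f$ for every tame function $f$ on every $G$-flow.
\end{definition}

Thus $G$ is tame-trivial if and only if $T(G)=G$.

\begin{lemma}\label{kernel}
$T(G)$ is a closed normal subgroup of $G$. Every continuous homomorphism $G\to G'$ maps $T(G)$ into $T(G')$.
\end{lemma}

\begin{proof}
The stabilizer of a continuous function on a flow is a closed subgroup, so $T(G)$ is one too. If $f$ is tame and $h\in G$, then $f\circ h$ is tame. For $g\in T(G)$ we therefore have $f\circ h\circ g=f\circ h$, that is, $f\circ(hgh^{-1})=f$. Finally, a continuous homomorphism $G\to G'$ turns each $G'$-flow into a $G$-flow, and tame functions remain tame.
\end{proof}

\begin{proposition}\label{implications}
Every tame-trivial topological group $G$ has properties \emph{(b)}, \emph{(c)} and \emph{(d)} of Theorem~\ref{main}.
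\end{proposition}

\begin{proof}
A nontrivial flow carries a continuous function that is not invariant, and hence not tame. So (b) follows from Lemma~\ref{wild}.

For (c), let $\pi$ be a representation on $V$, and let $v\in V$ be a non-fixed vector. The unit ball of $V^*$, with the weak$^*$ topology and the action $g\psi=\psi\circ\pi(g^{-1})$, is a $G$-flow. The function $f(\psi)=\psi(v)$ is not invariant, so some sequence $(f\circ g_n)_{n\in\N}$ is independent. By Lemma~\ref{wild}(1), the sequence $(\pi(g_n^{-1})v)_{n\in\N}$ has no weakly Cauchy subsequence. Now apply Theorem~\ref{rosenthal}(1).

For (d), let $j\colon G\to S$ be a semitopological compactification. By density, $j(e)$ is an identity for $S$, and so each $j(g)$ is invertible. Lawson's theorem (\cite{La}) says that the multiplication of a compact semitopological monoid is jointly continuous at $(s,t)$ whenever $s$ is invertible. Hence $S$ is a $G$-flow under $(g,s)\mapsto j(g)s$. Every element of $E(S,G)$ is left multiplication by an element of $S$, and is therefore continuous. By (b) the flow is trivial. So $j$ is constant and $S$ is a singleton.
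\end{proof}

\subsection{Finite unions}

Let $\fin$ be the set of nonempty finite subsets of $\N$. For $A,B\in\fin$, write $A<B$ if $\max A<\min B$. A {\em block sequence} is a finite or infinite sequence in $\fin$ that is increasing in this sense. The next result is the multidimensional form of Hindman's theorem (\cite{Hi}), which is the case $m=1$.

\begin{theorem}[Milliken \cite{Mi}, Taylor \cite{Tay}]\label{MT}
Let $m\in\N$, and colour the block sequences of length $m$ with finitely many colours. Then there is an infinite block sequence $(C_n)_{n\in\N}$ such that all block sequences of length $m$ whose terms are finite unions of sets $C_n$ have the same colour.
\end{theorem}

The following theorem says that tame functions cannot always detect that a common piece has been added to $k$ disjoint sets. Nothing at all is assumed about the maps $\gamma_j$, and $\delta$ may be chosen independently of $k$. Products are taken from left to right in increasing order of the index.

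\begin{theorem}\label{key}
Let $X$ be a $G$-flow, let $f_1,\ldots,f_r\in C(X)$ be tame, and let $y_1,\ldots,y_r\in X$. Let $\gamma_1,\ldots,\gamma_k\colon\fin\to G$ be arbitrary maps and let $\delta>0$. Then there are pairwise disjoint $B,F_1,\ldots,F_k\in\fin$ such that the elements
$$h=\prod_{j=1}^k\gamma_j(F_j)\qquad\text{and}\qquad h'=\prod_{j=1}^k\gamma_j(F_j\cup B)$$
satisfy $|f_i(h'y_i)-f_i(hy_i)|<\delta$ for every $i\leq r$.
\end{theorem}

\begin{proof}
We add the common piece to one set at a time. Write block sequences of length $2k+1$ as $\mathbf B=(B_{-k},\ldots,B_0,\ldots,B_k)$, and for $0\leq t\leq k$ put
$$w_t(\mathbf B)=\prod_{j=1}^{t}\gamma_j(B_{-j}\cup B_0\cup B_j)\prod_{j=t+1}^{k}\gamma_j(B_{-j}\cup B_j).$$
Let $\eta=\delta/(k+1)$. Colour $\mathbf B$ with the list of integers $\lfloor f_i(w_t(\mathbf B)y_i)/\eta\rfloor$, for $1\leq i\leq r$ and $0\leq t\leq k$. The $f_i$ are bounded, so there are finitely many colours. Let $(C_n)_{n\in\N}$ be given by Theorem~\ref{MT}. The map $F\mapsto\bigcup_{n\in F}C_n$ preserves unions, disjointness and the relation $<$. After composing each $\gamma_j$ with it, we may assume that all $\mathbf B$ have the same colour.

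Fix $i$, and write $f=f_i$ and $y=y_i$. There are integers $c_0,\ldots,c_k$ such that
\begin{equation}\label{homog}
f(w_t(\mathbf B)y)\in I_t:=[c_t\eta,(c_t+1)\eta)\qquad\text{for all }\mathbf B\text{ and }t.
\end{equation}
We claim that $|c_t-c_{t-1}|\leq1$ for $1\leq t\leq k$.

Fix such a $t$. For $n\in\N$ let $m_n=2kn$ and
$$g_n=\prod_{j=1}^{t-1}\gamma_j(\{m_n-j,\,m_n,\,m_n+j\}),$$
an empty product being the identity. Given $N\in\N$ and $A\subseteq\{1,\ldots,N\}$, define
\begin{align*}
D&=\{k+1-t\}\cup\{m_s : s\in A\}\cup\{m_{N+1}+t\},\\
z_{N,A}&=\gamma_t(D)\Biggl(\prod_{j=t+1}^k\gamma_j(\{k+1-j,\,m_{N+1}+j\})\Biggr)y.
\end{align*}
For each $n\leq N$ consider the sets
\begin{align*}
B_j&=\{m_n+j\}&&\text{for }|j|<t,\\
B_{-t}&=\{d\in D : d<m_n\},\quad B_t=\{d\in D : d>m_n\},\\
B_{-j}&=\{k+1-j\},\quad B_j=\{m_{N+1}+j\}&&\text{for }t<j\leq k.
\end{align*}
They form a block sequence $\mathbf B$, because $m_1=2k$ and consecutive numbers $m_s$ are $2k$ apart. Moreover, $D=B_{-t}\cup B_0\cup B_t$ if $n\in A$, and $D=B_{-t}\cup B_t$ if $n\notin A$. So $g_nz_{N,A}$ equals $w_t(\mathbf B)y$ in the first case and $w_{t-1}(\mathbf B)y$ in the second. By \eqref{homog}, for all $n\leq N$,
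$$f(g_nz_{N,A})\in
\begin{cases}I_t&\text{if }n\in A,\\ I_{t-1}&\text{if }n\notin A.\end{cases}$$
If $|c_t-c_{t-1}|\geq2$, there are numbers $a<b$ lying strictly between the intervals $I_{t-1}$ and $I_t$. Since $g_n$ depends on neither $N$ nor $A$, these numbers witness that $(f\circ g_n)_{n\in\N}$ is independent. This contradicts the tameness of $f$ and proves the claim.

It follows that $|c_k-c_0|\leq k$. Hence, for every $\mathbf B$ and every $i$,
$$|f_i(w_k(\mathbf B)y_i)-f_i(w_0(\mathbf B)y_i)|<(k+1)\eta=\delta.$$
To finish, take any $\mathbf B$ and let $B=B_0$ and $F_j=B_{-j}\cup B_j$.
\end{proof}

\section{The submeasure and its groups}

To deduce from Theorem~\ref{key} that $g\in T(G)$, we need maps $\gamma_j$ for which $h$ is always close to the identity and $h'$ is always close to $g$. We will design a submeasure that provides them. The point is that these requirements can be met exactly, so long as only a few of them are imposed at a time.

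\begin{definition}
Let $L\in\N$ and $k=L^2+1$.
\begin{enumerate}
\item A tuple $\mathbf F=(F_1,\ldots,F_k)\in\fin^k$ has {\bf type $0$} if its entries are pairwise disjoint, and {\bf type $1$} if every two of its entries intersect.
\item $\Omega_L$ is the Cantor space of all functions $\{1,\ldots,k\}\times\fin\to\{0,1\}$.
\item A point $\xi\in\Omega_L$ {\bf recognizes} a tuple $\mathbf F$ of type $i\in\{0,1\}$ if
$$\sum_{j=1}^k\xi(j,F_j)=i.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{recognize}
Given at most $L$ tuples in $\fin^{L^2+1}$, each of type $0$ or $1$, some $\xi\in\Omega_L$ recognizes them all.
\end{lemma}

\begin{proof}
Any two entries of such a tuple determine its type. So a tuple of type $0$ and a tuple of type $1$ agree in at most one position. There are at most $L^2$ pairs of given tuples, and $L^2+1$ positions. Hence there is a position $j_0$ in which no two given tuples of different types agree. Set $\xi(j,F)=1$ if $j=j_0$ and $F$ is the $j_0$-th entry of a given tuple of type $1$, and set $\xi(j,F)=0$ otherwise.
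\end{proof}

We now define $\mu$ by weighted covers, as is usual in constructions of pathological submeasures (cf.\ \cite{HC}).

\begin{definition}\label{def:mu}
Let $\Omega=\prod_{L\in\N}\Omega_L$, with points written $\omega=(\omega_L)_{L\in\N}$.
\begin{enumerate}
\item An {\bf error set of level $L$} is a clopen set of the form
$$\{\omega\in\Omega : \omega_L\text{ does not recognize }\mathbf F\},$$
where $\mathbf F\in\fin^{L^2+1}$ has type $0$ or $1$. Its {\bf weight} is $1/L$.
\item For clopen $E\subseteq\Omega$, let $w(E)\in[0,\infty]$ be the infimum of the total weights of the finite families of error sets that cover $E$. Put $\mu(E)=\min\{1,w(E)\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{submeasure}
The function $\mu$ is a submeasure on the Cantor space $\Omega$. It satisfies $\mu(\Omega)=1$, and $\mu(E)\leq1/L$ for each error set $E$ of level $L$.
\end{lemma}

\begin{proof}
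Monotonicity, subadditivity, the equality $\mu(\varnothing)=0$ and the bound for error sets are immediate from the definition. Let $E$ be a nonempty clopen set, and choose $L_0\in\N$ such that membership in $E$ depends only on $\omega_1,\ldots,\omega_{L_0}$. Consider a finite family of error sets of total weight less than $1/L_0$. It has no member of level at most $L_0$, and it has fewer than $L$ members of each level $L>L_0$. Choose $\omega_1,\ldots,\omega_{L_0}$ so as to ensure that $\omega\in E$. For each $L>L_0$, use Lemma~\ref{recognize} to choose $\omega_L$ so that $\omega$ avoids the members of level $L$. The resulting point shows that the family does not cover $E$. Hence $\mu(E)\geq1/L_0>0$. For $E=\Omega$ we can take $L_0=1$.
\end{proof}

\begin{theorem}\label{simplefunctions}
For every topological group $H$, the group $S(\mu,H)$ is tame-trivial.
\end{theorem}

\begin{proof}
Let $f$ be a tame function on an $S(\mu,H)$-flow $X$, let $y\in X$, and let $g\in S(\mu,H)$. Given $L\in\N$, put $k=L^2+1$ and define $\gamma_1,\ldots,\gamma_k\colon\fin\to S(\mu,H)$ by
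$$\gamma_j(F)(\omega)=g(\omega)^{\omega_L(j,F)}.$$
If $\mathbf F$ has type $i$ and $\omega_L$ recognizes $\mathbf F$, then $\prod_j\gamma_j(F_j)$ takes the value $g(\omega)^i$ at $\omega$. So this product agrees with $g^i$ outside a set of submeasure at most $1/L$.

Apply Theorem~\ref{key} to $f$ and $y$ with $\delta=1/L$, and call the resulting elements $h_L$ and $h_L'$. The tuple $(F_1,\ldots,F_k)$ has type $0$, while $(F_1\cup B,\ldots,F_k\cup B)$ has type $1$. Consequently $h_L\to e$ and $h'_L\to g$ as $L\to\infty$. Since $|f(h'_Ly)-f(h_Ly)|<1/L$, we conclude that $f(gy)=f(y)$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Main Theorem~\ref{main}]
Let $\mu$ be as in Definition~\ref{def:mu} and let $H$ be Polish. The group $S(\mu,H)$ is first countable, and it is Hausdorff by Lemma~\ref{submeasure}, so it is metrizable. It is separable because $H$ is separable and $\Omega$ has only countably many clopen sets. Its two-sided completion $G$ is therefore Polish. As $\mu(\Omega)=1$, the constant functions form a topological copy of $H$. This copy is closed, as is every Polish subgroup of a Polish group.

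By Theorem~\ref{simplefunctions} and Lemma~\ref{kernel}, the closed subgroup $T(G)$ contains the dense subgroup $S(\mu,H)$. This proves (a), and Proposition~\ref{implications} yields (b), (c) and (d).

Finally let $H=\T$. We use the usual Baire category argument for a dense union of tori. For a nonempty open $U\subseteq G$, the set
$$O_U=\{g\in G : g^n\in U\text{ for some }n\in\Z\}$$
is open. To see that it is dense, let $U'\subseteq G$ be open and nonempty. Choose locally constant functions in $U$ and in $U'$, and a finite clopen partition of $\Omega$ on whose cells both are constant. The functions that are constant on these cells form a finite-dimensional torus meeting both $U$ and $U'$. By Kronecker's theorem, the topological generators of this torus are dense in it. So one of them lies in $U'$, and it belongs to $O_U$. Now let $U$ range over a countable base. The intersection of the sets $O_U$ is nonempty, and each of its elements generates a dense subgroup of $G$.
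\end{proof}

\section{Examples and open problems}

The groups of the Main Theorem were built for the purpose. We now show that several classical groups are tame-trivial too, and hence have properties (b)--(d) by Proposition~\ref{implications}. Homeomorphism groups of compact metric spaces carry the topology of uniform convergence.

\subsection{Universal Polish groups}

Let $\mathbb U_1$ be the Urysohn space of diameter $1$, also called the Urysohn sphere, and let $Q=[0,1]^\N$ be the Hilbert cube.

\begin{example}
{\em The isometry group $\iso(\mathbb U_1)$, with the topology of pointwise convergence, is tame-trivial.}

Uspenskij (\cite{Us08}) proved that this group contains a copy of every Polish group, and that it has no closed normal subgroups other than the two obvious ones. By the first fact, Theorem~\ref{main} and Lemma~\ref{kernel}, the closed normal subgroup $T(\iso(\mathbb U_1))$ is nontrivial. By the second, it is the whole group.
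\end{example}

\begin{example}
{\em The group $\homeo(Q)$ is tame-trivial.}

We use two classical results. By Keller's theorem (\cite{Ke}), every infinite-dimensional compact convex subset of $\ell_2$, and hence of a countable product of compact intervals, is homeomorphic to $Q$. By Chapman's approximation theorem for cell-like maps (\cite{Ch}), every continuous surjection between copies of $Q$ with contractible fibres is a uniform limit of homeomorphisms. The use of Keller's theorem below follows \cite{Us86}, and that of the shift is suggested by \cite{GW}.

Write $T_Y$ for $T(\homeo(Y))$. Suppose that $p\colon Y\to Y'$ is a surjection as in Chapman's theorem, and that $h\in\homeo(Y)$ and $h'\in\homeo(Y')$ satisfy $p\circ h=h'\circ p$. We claim that
\begin{equation}\label{descend}
h\in T_Y\quad\text{implies}\quad h'\in T_{Y'}.
\end{equation}
Indeed, let $p_n\colon Y\to Y'$ be homeomorphisms converging uniformly to $p$. By Lemma~\ref{kernel}, $p_nhp_n^{-1}\in T_{Y'}$. The uniform distance from $p_nhp_n^{-1}$ to $h'$ equals that from $p_nh$ to $h'p_n$, which tends to $0$. Since $T_{Y'}$ is closed, \eqref{descend} follows.

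Consider the countable group $A=S(\mu,\Z)$. Its topology is given by the invariant metric $d(a,b)=\mu(\{\omega : a(\omega)\neq b(\omega)\})$. Let $Y\subseteq Q^A$ be the set of maps $A\to Q$ all of whose coordinate functions are $1$-Lipschitz. This set is compact and convex, and it is an $A$-flow under $(ay)(b)=y(a+b)$. Distinct elements of the subgroup $\Z\subseteq A$ of constants are at distance $1$. So every function $\Z\to[0,1]$ is $1$-Lipschitz, and it extends to a $1$-Lipschitz function $A\to[0,1]$. Hence the restriction map $p\colon Y\to Q^\Z$ is onto. As $p$ is affine, its fibres are convex and $Y$ is infinite-dimensional. Thus $Y$ is a copy of $Q$.

By Theorem~\ref{simplefunctions} and Lemma~\ref{kernel}, the constant $1\in A$ acts on $Y$ as an element of $T_Y$. The map $p$ intertwines this element with the shift $\sigma$ of $Q^\Z$, given by $(\sigma x)_n=x_{n+1}$. So $\sigma\in T_{Q^\Z}$ by \eqref{descend}.

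Now let $g\in\homeo(Q)$, and define $\Phi\in\homeo(Q^\Z)$ by $(\Phi x)_n=g^n(x_n)$. By normality, $\sigma^{-1}\Phi^{-1}\sigma\Phi\in T_{Q^\Z}$. This commutator is the map $(x_n)_{n\in\Z}\mapsto(g(x_n))_{n\in\Z}$. Applying \eqref{descend} to the projection $x\mapsto x_0$, we obtain $g\in T_Q$.
\end{example}

\subsection{Homeomorphism groups of manifolds}

For manifolds we return to Theorem~\ref{key}. This time we will recover a given element from two copies of $h'$, one of them conjugated by an element close to the identity. To do so we must strengthen pointwise convergence.

\begin{lemma}\label{baire}
Let $X$ be a metrizable $G$-flow whose points are separated by a countable family of tame functions. Let $(g_n)_{n\in\N}$ be a sequence in $G$ such that $g_ny\to y$ for all $y$ in a dense set $D\subseteq X$. Then, after passing to a subsequence, there is a dense set of points $y\in X$ such that $g_ny_n\to y$ whenever $y_n\to y$.
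\end{lemma}

\begin{proof}
By Theorem~\ref{rosenthal}(2) and a diagonal argument, we may assume that $(f\circ g_n)_{n\in\N}$ converges pointwise for each $f$ in the given family. Since $X$ is compact and the family separates points, $(g_ny)_{n\in\N}$ converges for every $y\in X$. Fix a compatible metric $d$. For each $\varepsilon>0$, the closed sets
$$X_{N,\varepsilon}=\{y : d(g_ny,g_my)\leq\varepsilon\text{ for all }n,m\geq N\},\qquad N\in\N,$$
cover $X$. By the Baire category theorem, the open set $W_\varepsilon=\bigcup_N\inte X_{N,\varepsilon}$ is dense. Letting $m\to\infty$, we see that $d(g_ny,y)\leq\varepsilon$ for $n\geq N$ and $y\in D\cap\inte X_{N,\varepsilon}$. By continuity, the same inequality holds on all of $\inte X_{N,\varepsilon}$. So every point of the dense set $\bigcap_{l\in\N}W_{1/l}$ is as required.
\end{proof}

\begin{theorem}\label{manifolds}
If $M$ is a closed connected manifold of dimension $m\geq2$, then $\homeo_0(M)$ is tame-trivial.
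\end{theorem}

\begin{proof}
The group $G=\homeo_0(M)$ is simple, by the theorem of Fisher (\cite{Fi}) together with the fragmentation theorem of Edwards and Kirby (\cite{EK}). So it suffices to find one nontrivial element of $T(G)$.

Inside a chart of $M$, take a standard copy of $(\R/\Z)\times\{z\in\R^{m-1} : |z|\leq1\}$. For $a\in C[0,1]$ with $a(1)=0$, and for $\theta\in\homeo_+[0,1]$, define
$$\tau_a(s,z)=(s+a(|z|),z),\qquad \rho_\theta(s,z)=\bigl(s,\theta(|z|)z/|z|\bigr),$$
with $\rho_\theta(s,0)=(s,0)$. Extend both maps by the identity to all of $M$. Then $a\mapsto\tau_a$ and $\theta\mapsto\rho_\theta$ are continuous homomorphisms with connected domains, so they take values in $G$. They satisfy $\rho_\theta^{-1}\tau_a\rho_\theta=\tau_{a\circ\theta}$. Let $c(r)=r(1-r)$. We will show that $\tau_c$, which is not the identity, belongs to $T(G)$.

Let $f$ be a tame function on a $G$-flow $X$. The map $g\mapsto f\circ g$ is norm continuous and $G$ is separable. Hence the translates of $f$ generate a separable, invariant, closed unital subalgebra of $C(X)$. Passing to the corresponding factor, we may assume that $X$ is metrizable and that its points are separated by countably many translates $f_1,f_2,\ldots$ of $f$, all of which are tame. Let $D=\{x_1,x_2,\ldots\}$ be dense in $X$. It is enough to prove that $\tau_c$ acts trivially on $X$.

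\medskip
\noindent{\bf Step 1:} {\em A sequence of twists that tends to the identity on $D$.} Fix $k\geq2$, and choose pairwise disjoint nondegenerate closed intervals $J_n\subseteq(0,1/k)$, $n\in\N$. By the {\em bump} on an interval we mean the continuous function that vanishes outside it, equals $1$ on its middle third, and is affine on each of the other two thirds. For $F\in\fin$, let $\alpha_F\colon[0,1]\to[0,1]$ be the sum of the bumps on the intervals $J_n+i/k$, for $n\in F$ and $0\leq i<k$.

Apply Theorem~\ref{key} with $\gamma_j(F)=\tau_{c\alpha_F/k}$ for all $j\leq k$, with $\delta=1/k$, and with all the pairs $(f_i,x_l)$ for $i,l\leq k$. In terms of the resulting sets $B,F_1,\ldots,F_k$, put
$$b_k=\tfrac1k\,c\,\alpha_{F_1\cup\cdots\cup F_k}\qquad\text{and}\qquad a_k=c\,\alpha_B+b_k.$$
Then $h=\tau_{b_k}$ and $h'=\tau_{a_k}$, so that
$$|f_i(\tau_{a_k}x_l)-f_i(\tau_{b_k}x_l)|<1/k\qquad\text{for }i,l\leq k.$$
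Since $\|b_k\|_\infty\leq1/k$ and the $f_i$ separate points, it follows that $\tau_{a_k}x\to x$ as $k\to\infty$, for each $x\in D$.

\medskip
\noindent{\bf Step 2:} {\em Two such twists approximate $\tau_c$.} Keeping $k$ and $B$ as above, let $t_1<\cdots<t_q$ be the break points of $\alpha_B$, four for each bump. On the successive intervals $[t_l,t_{l+1}]$, the function $\alpha_B$ cyclically rises, equals $1$, falls, and equals $0$. Since the bumps repeat with period $1/k$, we have
$$t_1<1/k,\qquad t_{q-2}>1-1/k,\qquad t_{l+2}-t_l\leq1/k.$$
Let $\theta_k\in\homeo_+[0,1]$ send $t_l$ to $t_{l+2}$ for $1\leq l\leq q-2$, and be affine on each interval into which $t_1,\ldots,t_{q-2}$ divide $[0,1]$. Then $\|\theta_k-\mathrm{id}\|_\infty\leq1/k$, and
$$\alpha_B\circ\theta_k=1-\alpha_B\quad\text{on }[t_1,t_{q-2}].$$
The function $c$ is $1$-Lipschitz, and it is at most $1/k$ outside this interval. Therefore
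\begin{align*}
\|a_k\circ\theta_k+a_k-c\|_\infty&\leq2\|b_k\|_\infty+\|c\circ\theta_k-c\|_\infty\\
&\qquad+\|c\,(\alpha_B\circ\theta_k+\alpha_B-1)\|_\infty\leq4/k.
\end{align*}
Thus, in $G$,
\begin{equation}\label{twice}
\rho_{\theta_k}\to e\qquad\text{and}\qquad\rho_{\theta_k}^{-1}\tau_{a_k}\rho_{\theta_k}\tau_{a_k}\to\tau_c.
\end{equation}

\medskip
\noindent{\bf Step 3:} {\em Conclusion.} By Step~1, Lemma~\ref{baire} applies to the sequence $(\tau_{a_k})_{k\geq2}$. Pass to the subsequence that it provides, and let $y$ belong to the resulting dense set. Using alternately the property of $y$ and the first half of \eqref{twice}, we find that each of the sequences
$$\tau_{a_k}y,\qquad\rho_{\theta_k}\tau_{a_k}y,\qquad\tau_{a_k}\rho_{\theta_k}\tau_{a_k}y,\qquad\rho_{\theta_k}^{-1}\tau_{a_k}\rho_{\theta_k}\tau_{a_k}y$$
converges to $y$. By \eqref{twice}, the last one also converges to $\tau_cy$. So $\tau_c$ fixes a dense subset of $X$, and hence all of $X$.
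\end{proof}

\subsection{Abelian groups}

Theorem~\ref{key} also applies to the group $c_0$ studied by Ferri and Galindo. The outcome shows why this group could not have been used to solve Problem~\ref{probA}.

\begin{example}
{\em The tame functions on the additive group $c_0$ do not generate its topology, and yet $c_0$ is Rosenthal representable.}

Take finitely many tame functions $\varphi_i(g)=f_i(gy_i)$ on $c_0$. By forming a product, we may assume that they come from a single flow. Let $\delta>0$, and apply Theorem~\ref{key} with $\gamma_j(F)=\frac1k\mathbf 1_F$. We get $\|h\|=1/k$ and $\|h'\|=1$. For large $k$, continuity then gives $|\varphi_i(h')-\varphi_i(0)|<2\delta$ for every $i$. So $0$ is in the closure of the unit sphere for the topology generated by the tame functions.

On the other hand, let $V$ be the space of norm convergent sequences in $L^2(\R)$, with the supremum norm. It has separable dual, so it is Rosenthal. For $x\in c_0$, let $\pi(x)$ translate the $n$-th term of a sequence by $x_n$. This defines a representation of $c_0$ on $V$, because translations by small amounts converge to the identity uniformly on compact subsets of $L^2(\R)$. If $v$ is the constant sequence with value $\mathbf 1_{[0,1]}$, then
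$$\|\pi(x)v-v\|^2=2\min\{\|x\|,1\}.$$
Hence $\pi$ is a topological embedding.
\end{example}

Our solution of Problem~\ref{probB} eliminates all representations on Rosenthal spaces at once. It does not tell us whether Theorem~\ref{known} has an exact abelian counterpart.

\begin{problem}
Is there a nontrivial abelian Polish group that is Rosenthal representable, but has only trivial representations on reflexive spaces?
\end{problem}

The submeasure $\mu$ is {\em pathological}, meaning that it dominates no nonzero measure $\nu$. Otherwise, $S(\mu,\T)$ would have a nontrivial representation by multiplication operators on the complex space $L^2(\nu)$. Schneider and Solecki (\cite{SS}) showed that being pathological suffices to rule out nontrivial unitary representations. Our proof uses much more about $\mu$, which suggests a last question.

\begin{problem}
For which pathological submeasures $\varphi$ is the group $L^0(\varphi,\T)$ tame-trivial?
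\end{problem}

\end{document}
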